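# Pauli domination and transport bounds for fermionic point processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** The positions of finitely many fermions form a point process, which is determinantal for a Slater determinant and may be far from determinantal otherwise. We ask which couplings of such processes are guaranteed by their one-particle density matrices. First, the configuration of *any* state built from orbitals in a subspace $H$ can be realized as a subset of the determinantal process of $H$. Second, if an $N$-particle state has on average $\delta$ particles outside $H$, the inclusion can be made to fail at no more than $\sqrt{N\delta}+\delta/2$ points on average, and the leading term is optimal. Third, the transport distance between two determinantal measures is at most the trace norm of the difference of their kernels. On sofic groups this answers a question of Lyons and Thom, whose bound had exponent $1/3$. As applications, for odd $m$ the Laughlin state at filling $1/m$ is a subset of a Ginibre ensemble, $\mathrm{Sine}_{2m}$ is a subset of the sine process, and one-particle estimates for Hartree–Fock dynamics yield couplings of entire configurations.

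## 1 Introduction

Fermionic point processes describe electrons in a band, eigenvalues of random matrices, and edges of random spanning trees. Their low-order correlations are often accessible, but many questions concern the whole configuration: whether it percolates, how large a matching it contains, or how many of its points must be changed to obtain a sample from a simpler model. A coupling answers many such questions at once. If two processes can be built together so that $X\subseteq Y$, every increasing statistic of $X$ is controlled by $Y$. If they can be built so that $X\triangle Y$ is small, every Lipschitz statistic is.

For a countable set $E$ and a positive contraction $Q$ on $\ell^2(E)$, the determinantal measure $\mathbf P^Q$ is the law of a random set $Y$ with $\Pr(A\subseteq Y)=\det Q[A,A]$ for all finite $A$. When $Q$ is the orthogonal projection onto $H$, we write $\mathbf P^H$. We write $\mu\preceq\nu$ if $\mu$ and $\nu$ have a coupling with $X\subseteq Y$. On a finite set, this holds if and only if $\mu(f)\le\nu(f)$ for all increasing $f$ (Strassen, 1965).

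The basic comparison theorem is
$$0\le Q\le Q'\le I\quad\Longrightarrow\quad \mathbf P^Q\preceq\mathbf P^{Q'}.\tag{1}$$
Lyons (2003) proved it for projections and for commuting kernels, following Feder and Mihail (1992). The general case is due to Borcea et al. (2009), and Goldman (2010) transferred such results to continuous spaces. Lyons and Thom (2016) showed that the coupling can be chosen invariant when the kernels are equivariant under a sofic group.

Two problems are left by this theory. The first concerns kernels that are not ordered. For equivariant kernels on a sofic group, Lyons and Thom bound Ornstein's distance $\bar d(\mathbf P^Q,\mathbf P^{Q'})$ by a constant times $\|Q-Q'\|_1^{1/3}$. They note that the bound improves to $\|Q-Q'\|_1$ for commuting kernels, as on $\mathbb Z^d$ (Lyons and Steif, 2003), and leave open whether it always does.

The second concerns states that are not determinantal. Lyons (2014) asks for further sufficient conditions for domination. The natural candidates on the smaller side of (1) are interacting fermions, but these need not be negatively correlated. For example, the state $(e_1\wedge e_2+e_3\wedge e_4)/\sqrt2$ occupies sites 1 and 2 together or not at all. Arguments that assume negative dependence of both measures therefore do not apply.

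We answer the question of Lyons and Thom affirmatively, and we extend domination to arbitrary fermionic states. The Pauli principle bounds the probability that one site is occupied by the corresponding probability in the filled band. We show that this bound upgrades to an inclusion of whole configurations, which we call *Pauli domination*. We then give a quantitative form for states that lie only approximately in the band.

Our arguments build on three earlier ones. The induction behind Pauli domination is that of Feder and Mihail (1992) and Lyons (2003). The new point is that it requires no determinantal structure of the smaller measure. The passage to continuous spaces is Goldman's. The quantitative form changes one particle at a time, as in the quantum Wasserstein distance of De Palma et al. (2021), which Boccato et al. (2025) used to compare Slater determinants and their point processes.

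Section 2 establishes Pauli domination, Section 3 gives the transport bounds, and Section 4 treats Coulomb gases and mean-field dynamics. All proofs are in the Supplement.

## 2 Pauli domination

Let $\mathcal X$ be a Polish space with a $\sigma$-finite Borel measure, and let $\mathfrak h=L^2(\mathcal X)$. For a subspace $H\subseteq\mathfrak h$, let $\Lambda^NH$ be the space of antisymmetric elements of $H^{\otimes N}$. We normalize wedge products by
$$(u_1\wedge\dots\wedge u_N)(x_1,\dots,x_N)=\det[u_i(x_j)]/\sqrt{N!}.$$

**Definition 2.1** (Fermionic point process). A *state* is a unit vector $\Phi\in\Lambda^N\mathfrak h$. Its point process is $X=\{x_1,\dots,x_N\}$, where $(x_1,\dots,x_N)$ has density $|\Phi|^2$. We denote the law of $X$ by $\mu_\Phi$. The *one-particle density matrix* $\gamma$ is $N$ times the partial trace of $|\Phi\rangle\langle\Phi|$ over all variables but the first.

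For a finite set $E$ with counting measure, $\mu_\Phi(A)=|\langle e_A,\Phi\rangle|^2$, where $e_A$ is the wedge product of the coordinate vectors in $A$. If $H$ has finite dimension, the wedge product $\omega_H$ of an orthonormal basis of $H$ is a Slater determinant, and $\mu_{\omega_H}=\mathbf P^H$ is the determinantal process of $H$. The condition $\Phi\in\Lambda^NH$ says exactly that the range of $\gamma$ lies in $H$.

**Proposition 2.1** (Pauli domination). *Let $H\subseteq\mathfrak h$ have finite dimension. Then every state $\Phi\in\Lambda^NH$ satisfies $\mu_\Phi\preceq\mathbf P^H$.*

Taking $\Phi=\omega_W$ with $W\subseteq H$ recovers (1) for projections. In general, $\Phi$ is any superposition of such determinants. By averaging, the conclusion extends to mixed states and to random particle numbers.

The hypothesis is the weakest possible one that does not refer to the choice of sites. Indeed, if $\mathfrak h$ is identified with $\ell^2$ through a basis adapted to $H\oplus H^\perp$, then domination forces $\Phi\in\Lambda^NH$.

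Fully occupied orbitals give a matching lower bound.

**Corollary 2.1.** *Let $W\subseteq H$ have finite dimension, and let $\Phi=\omega_W\wedge\Phi'$ with $\Phi'$ a state in $\Lambda^k(H\ominus W)$. There is a coupling of $Z\sim\mathbf P^W$, $X\sim\mu_\Phi$ and $Y\sim\mathbf P^H$ with $Z\subseteq X\subseteq Y$.*

One may hope to prescribe the law of $Y\setminus X$ as well. The natural candidate is the law of the *hole state* $\Phi^\star$, the Hodge dual of $\Phi$ within $H$. For $\Phi=\omega_W$ the hole state is $\omega_{H\ominus W}$, and the existence of such a coupling is an open question of Lyons (2003; 2014). For general states it fails.

**Proposition 2.2.** *There are a four-dimensional subspace $H\subset\mathbb C^6$ and a state $\Phi\in\Lambda^2H$ such that no coupling of $X\sim\mu_\Phi$ and $X^\star\sim\mu_{\Phi^\star}$ has $X\cup X^\star\sim\mathbf P^H$.*

Thus domination is a consequence of antisymmetry alone, whereas a positive answer to Lyons's question would have to use the determinantal form of $\Phi$.

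## 3 Transport bounds

We now drop exact inclusion and count the points at which it fails. For a self-adjoint operator $D$, we write $D=D_+-D_-$ for its decomposition into positive and negative parts.

### 3.1 Determinantal measures

**Proposition 3.1** (Trace-norm bound). *Let $E$ be finite, and let $Q,Q'$ be positive contractions on $\mathbb C^E$. There is a coupling of $Y\sim\mathbf P^Q$ and $Y'\sim\mathbf P^{Q'}$ with*
$$\mathbb E|Y\setminus Y'|\le\operatorname{tr}(Q-Q')_+,\qquad \mathbb E|Y'\setminus Y|\le\operatorname{tr}(Q-Q')_-.$$

If $Q-Q'$ is diagonal, the one-point marginals show that no coupling does better. The trace norm $\operatorname{tr}|Q-Q'|$ is therefore exactly the largest Hamming transport distance between the two measures over all choices of orthonormal basis.

The same construction preserves symmetry. Let $\Gamma$ be a countable group with identity $o$. For a $\Gamma$-equivariant operator $T$ on $\ell^2(\Gamma)$, set $\tau(T)=\langle e_o,Te_o\rangle$ and $\|T\|_1=\tau(|T|)$. The distance $\bar d$ between two invariant measures is the minimum of $\Pr(o\in Y\triangle Y')$ over their invariant couplings.

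**Proposition 3.2** (The Lyons–Thom question). *Let $\Gamma$ be a finitely generated sofic group, and let $Q,Q'$ be $\Gamma$-equivariant positive contractions on $\ell^2(\Gamma)$. Then*
$$\bar d(\mathbf P^Q,\mathbf P^{Q'})\le\|Q-Q'\|_1 .$$

Equality holds when $Q\le Q'$, so the constant is optimal.

The proof is a short addition to the invariant coupling theorem of Lyons and Thom. One would like to pass from $Q$ to $Q'$ through their common upper bound $Q+(Q-Q')_-$, but this operator need not be a contraction. We instead alternate many small upward and downward steps along the segment from $Q$ to $Q'$. All intermediate kernels are then contractions, and the total cost is unchanged in the limit.

### 3.2 Interacting states

No bound of this kind can compare a general state with the determinantal measure whose kernel is $\gamma$. For example, let $|E|=2N$ with $N\ge2$, let $|A|=N$, and take $\Phi=(e_A+e_{E\setminus A})/\sqrt2$. Then $\gamma=I/2$, but $\mu_\Phi$ is at Hamming distance $N-O(\sqrt N)$ from independent fair coins. Projection kernels are different.

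**Proposition 3.3** (Approximate domination). *Let $\Phi\in\Lambda^N\mathfrak h$ be any state. Let $P$ be the projection onto a finite-dimensional subspace $H$, and put $\delta=\operatorname{tr}[(I-P)\gamma]$. There is a coupling of $X\sim\mu_\Phi$ and $Y\sim\mathbf P^H$ with*
$$\mathbb E|X\setminus Y|\le\sqrt{N\delta}+\frac\delta2 .\tag{2}$$
*For every $N$ and every $\delta\in[0,N]$, there is an example in which all couplings satisfy $\mathbb E|X\setminus Y|\ge\sqrt{N\delta}$.*

The bound does not depend on the dimension of $H$ or of $\mathfrak h$. In a continuous space, the points of $X\cap Y$ agree exactly, not merely up to a small displacement. When $\dim H=N$, the bound becomes two-sided.

**Corollary 3.1.** *Suppose that $\dim H=N$, and put $\eta=\operatorname{tr}|\gamma-P|$. There is a coupling with*
$$\mathbb E|X\triangle Y|\le\sqrt{2N\eta}+\eta/2 .$$
*Conversely, if the sites are taken to be an eigenbasis of $\gamma-P$, every coupling has $\mathbb E|X\triangle Y|\ge\eta$.*

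Hence, along a sequence of states, $\operatorname{tr}|\gamma-P|=o(N)$ if and only if the configurations can be coupled with $o(N)$ expected disagreements, uniformly over the choice of sites.

## 4 Applications

### 4.1 Coulomb gases and the Laughlin state

Let $w$ be a finite measure on $\mathbb C$ with infinite support and finite moments of all orders. Write $\Delta(z)=\prod_{i<j}(z_i-z_j)$. The $N$-point $\beta$-ensemble has density proportional to $|\Delta|^\beta$ with respect to $w^{\otimes N}$.

**Proposition 4.1.** *Let $m$ be a positive odd integer. Let $F\ne0$ be a symmetric polynomial in $N$ variables, of degree at most $r$ in each. The process with density proportional to $|\Delta^mF|^2$ can be coupled as a subset of the $\beta=2$ ensemble with the same $w$ and*
$$M=m(N-1)+r+1$$
*points. If $F=1$ and $w$ has unbounded support, no smaller $M$ is possible.*

For $w(dz)=e^{-|z|^2}dz$ and $F=1$, this places the Laughlin state inside a Ginibre ensemble. General $F$ allows quasi-holes. The incompressibility estimates of Lieb et al. (2019) give a better density for these states, smaller by the factor $m$, but they concern particle numbers in large regions. Proposition 4.1 applies at all scales and to all increasing events.

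Uniform measure on the circle gives the circular ensembles, and hence a statement about their bulk limits.

**Corollary 4.1.** *For every positive odd $m$, there is a translation-invariant coupling in which $\mathrm{Sine}_{2m}$, scaled to intensity $1/m$, is a subset of the sine process of intensity one.*

Other relations across values of $\beta$ have a different form. Decimation identities link $\beta=2/k$ with $\beta=2k$ (Forrester, 2009), and the orderings of Baslingker (2023) compare the positions of extreme eigenvalues.

### 4.2 Mean-field dynamics

Benedikter et al. (2014) consider $N$ fermions in the mean-field regime, with a regular interaction, started from a Slater determinant that has a semiclassical structure. They prove
$$\operatorname{tr}|\gamma_t-P_t|\le C(t)N^{1/6},$$
where the rank-$N$ projection $P_t$ solves the Hartree–Fock equation.

Corollary 3.1 turns this into a statement about all $N$ particles. At each fixed time, their positions can be coupled with the determinantal process of $P_t$ so that the expected number of disagreements is $O(N^{7/12})$.

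## 5 Discussion

The one-particle density matrix controls couplings in two settings. Among determinantal measures, it controls the transport distance linearly. Among all fermionic states, its support gives exact domination, and its mass outside a subspace gives domination up to an error of optimal order.

Several questions remain. We do not know whether the term $\delta/2$ can be removed from (2). Proposition 4.1 uses the antisymmetry of $\Delta^m$, so it says nothing for even $m$. Finally, Proposition 2.2 rules out the interacting version of Lyons's union question, but it does not decide the original one.

## Supplementary material

### A Proofs

We repeatedly *glue* couplings. Given couplings of $(U,V)$ and $(V,W)$, we take $U$ and $W$ conditionally independent given $V$. If both couplings are invariant under a countable group, so is the result.

For a finite orthonormal system $E\subset\mathfrak h$ and a state $\Psi\in\Lambda^N(\operatorname{span}E)$, let $\mu^E_\Psi(A)=|\langle e_A,\Psi\rangle|^2$ for $A\subseteq E$. The following lemma is the discretization argument of Goldman (2010), stated for general states.

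**Lemma A.1.** *Let $\Psi\in\Lambda^NH$ and $\Psi'\in\Lambda^{N'}H$ be states, where $\dim H<\infty$. Suppose that $\mu^E_\Psi\preceq\mu^E_{\Psi'}$ for every finite orthonormal system $E$ whose span contains $H$. Then $\mu_\Psi\preceq\mu_{\Psi'}$.*

*Proof.* We may assume $N\ge1$, and the hypothesis gives $N\le N'$. Let $x\in\mathcal X^N$ and $y\in\mathcal X^{N'}$ have densities $|\Psi|^2$ and $|\Psi'|^2$.

Fix a finite Borel partition $C_1,\dots,C_s$ of $\mathcal X$. Let $E_i$ be an orthonormal basis of $1_{C_i}H$, and let $E=\bigcup_iE_i$. The span of $E$ contains $H$. The function $e_A$ vanishes unless, for each $i$, exactly $|A\cap E_i|$ of its arguments lie in $C_i$. Therefore the cell counts of $x$ have the law of $(|A\cap E_i|)_i$ under $\mu_\Psi^E$, and likewise for $y$.

By hypothesis, the two count vectors can be coupled so that the first is at most the second in every coordinate. Sampling $x$ and $y$ given their counts, we obtain a coupling with an injection $\iota$ such that $x_i$ and $y_{\iota(i)}$ lie in the same cell for every $i$.

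For each $k\ge1$, choose a compact set that contains all coordinates of $x$ with probability at least $1-1/k$. Partition it into finitely many cells of diameter at most $1/k$, and add its complement as a last cell. Under the resulting couplings, the continuous function
$$(x,y)\mapsto\min_{\iota}\max_i\operatorname{dist}(x_i,y_{\iota(i)})$$
tends to zero in probability. The couplings have fixed marginals, so they are tight. Under any weak limit this function vanishes almost surely, which is the required inclusion. ∎

**Proposition 2.1.** *If $\dim H<\infty$ and $\Phi\in\Lambda^NH$ is a state, then $\mu_\Phi\preceq\mathbf P^H$.*

*Proof.* By Lemma A.1, we may assume that $\mathfrak h=\mathbb C^E$ with $E$ finite. By Strassen's theorem, it suffices to prove $\mu_\Phi(f)\le\mathbf P^H(f)$ for every increasing $f$. We use induction on $|E|$, for all $H$, $N$ and $\Phi$ simultaneously. The case $N=0$ is trivial.

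Let $P$ be the projection onto $H$, let $Y\sim\mathbf P^H$, and put $p_x=\|Pe_x\|^2=\Pr(x\in Y)$. If every $p_x$ is $0$ or $1$, then $H$ is a coordinate subspace and the claim is immediate. This includes $E=\emptyset$.

Otherwise, since $|Y|=\dim H$ is constant,
$$\sum_{x\in E}\operatorname{Cov}\bigl(f(Y),1_{\{x\in Y\}}\bigr)=0 .$$
The terms with $p_x\in\{0,1\}$ vanish. Hence some $x$ with $p:=p_x\in(0,1)$ has nonnegative covariance, which means that
$$m^+:=\mathbb E[f(Y)\mid x\in Y]\ \ge\ m^-:=\mathbb E[f(Y)\mid x\notin Y].\tag{3}$$

Set $u=Pe_x/\sqrt p$ and $H^+=H\cap e_x^\perp$, so that $H=\mathbb Cu\oplus H^+$. Write
$$u=\sqrt p\,e_x+\sqrt{1-p}\,v,$$
where $v$ is a unit vector in $\mathbb C^{E\setminus\{x\}}$. Both $u$ and $e_x$ are orthogonal to $H^+$, so $v$ is too. Put $H^-=\mathbb Cv\oplus H^+$. Both $H^+$ and $H^-$ are subspaces of $\mathbb C^{E\setminus\{x\}}$.

Decompose $\Phi=\Phi_0+u\wedge\Phi_1$, with $\Phi_0\in\Lambda^NH^+$, $\Phi_1\in\Lambda^{N-1}H^+$ and $\|\Phi_0\|^2+\|\Phi_1\|^2=1$. Then
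$$\Phi=\sqrt p\;e_x\wedge\Phi_1+\bigl(\Phi_0+\sqrt{1-p}\;v\wedge\Phi_1\bigr).\tag{4}$$
The first term collects the sets that contain $x$, and the bracket collects those that do not. For $X\sim\mu_\Phi$, we read off three facts:

1. $q:=\Pr(x\in X)=p\|\Phi_1\|^2\le p$.
2. If $q>0$, then given $x\in X$, the set $X\setminus\{x\}$ is the process of a state in $\Lambda^{N-1}H^+$.
3. Given $x\notin X$, the set $X$ is the process of a state in $\Lambda^NH^-$.

Applying (4) to $\omega_H=u\wedge\omega_{H^+}$ shows that the corresponding conditional laws for $Y$ are $\mathbf P^{H^+}$ and $\mathbf P^{H^-}$.

Now apply the induction hypothesis on $E\setminus\{x\}$ to the increasing functions $A\mapsto f(A\cup\{x\})$ and $A\mapsto f(A)$. Together with (3) and $q\le p$, it gives
$$\mu_\Phi(f)\le q\,m^++(1-q)\,m^-\le p\,m^++(1-p)\,m^-=\mathbf P^H(f).\qquad∎$$

**Corollary 2.1.** *If $\Phi=\omega_W\wedge\Phi'$ as above, there is a coupling with $Z\subseteq X\subseteq Y$.*

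*Proof.* By Proposition 2.1 and gluing, it suffices to prove $\mathbf P^W\preceq\mu_\Phi$. By Lemma A.1, we may work in $\mathbb C^E$ with $E$ finite.

Let $*$ be the antilinear Hodge star of $\mathbb C^E$. It is an isometry with $*e_A=\pm e_{E\setminus A}$. Up to a constant phase, it has the same form in every orthonormal basis. Using a basis adapted to $W\oplus W^\perp$, we see that $*\Phi$ lies in the exterior algebra of $W^\perp$, and that $*\omega_W$ is a phase times $\omega_{W^\perp}$.

Thus $E\setminus X\sim\mu_{*\Phi}$ and $E\setminus Z\sim\mathbf P^{W^\perp}$. Proposition 2.1 couples these sets with $E\setminus X\subseteq E\setminus Z$. ∎

**Proposition 2.2.** *For some $\Phi\in\Lambda^2H$, the laws $\mu_\Phi$ and $\mu_{\Phi^\star}$ have no coupling whose union has law $\mathbf P^H$.*

*Proof.* Let $E=\{1,2,3\}\cup\{1',2',3'\}$. On $\{1,2,3\}$ define the orthonormal vectors
$$a=\Bigl(\tfrac1{\sqrt3},\ \sqrt{\tfrac23},\ 0\Bigr),\qquad b=\Bigl(\tfrac1{\sqrt3},\ -\tfrac1{\sqrt6},\ \tfrac1{\sqrt2}\Bigr),$$
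and let $a',b'$ be their copies on the primed sites. Take
$$H=\operatorname{span}(a,b,a',b'),\qquad \Phi=(a\wedge a'-b\wedge b')/\sqrt2 .$$
The Hodge star of $H$ exchanges $a\wedge a'$ and $b\wedge b'$, up to a common phase. Hence $\mu_{\Phi^\star}=\mu_\Phi$.

We have $\mu_\Phi(\{i,j'\})=(a_ia_j-b_ib_j)^2/2$. For the family $G=\bigl\{\{1,2'\},\{2,1'\},\{2,2'\}\bigr\}$, this gives
$$\mu_\Phi(G)=\tfrac14+\tfrac14+\tfrac18=\tfrac58 .$$

A sample $Y\sim\mathbf P^H$ omits exactly one site from each triple, independently for the two triples. It omits site $i$ with probability $1-a_i^2-b_i^2$, that is, with probabilities $(1/3,1/6,1/2)$.

Let $n_G(Y)$ be the largest number of disjoint members of $G$ contained in $Y$. It equals $2$ if $3$ and $3'$ are omitted, $0$ if $2$ and $2'$ are omitted, and $1$ otherwise. Therefore
$$\mathbb E\,n_G(Y)=1+\tfrac14-\tfrac1{36}<\tfrac54 .$$

If $X\cup X^\star=Y$, then $X$ and $X^\star$ are disjoint, because $|Y|=4$. So $1_G(X)+1_G(X^\star)\le n_G(Y)$. The left side has mean $5/4$, a contradiction. ∎

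**Propositions 3.1 and 3.2.** *The transport distance between $\mathbf P^Q$ and $\mathbf P^{Q'}$ is at most the trace norm of $Q-Q'$.*

*Proof.* In the finite case, let $\tau=\operatorname{tr}$ and $\#A=|A|$. In the group case, let $\tau$ be as in Section 3.1 and $\#A=1_{\{o\in A\}}$. In both cases, $\mathbb E\,\#Y=\tau(K)$ for $Y\sim\mathbf P^K$.

We use one published result in each case. For finite $E$, it is (1). For $\Gamma$, it is the main theorem of Lyons and Thom (2016): *if $\Gamma$ is finitely generated and sofic, and $K\le K'$ are equivariant positive contractions on $\ell^2(\Gamma)$, then $\mathbf P^K$ and $\mathbf P^{K'}$ have an invariant coupling with $Y\subseteq Y'$.* Under any such coupling, $\mathbb E\,\#(Y'\setminus Y)=\tau(K'-K)$.

Put $D=Q-Q'$, so that $\|D\|\le1$. For an integer $n\ge2$, set $c=1-1/n$ and
$$Q_j=c\Bigl(Q-\frac jnD\Bigr)\quad(0\le j\le n),\qquad R_j=Q_j+\frac cnD_-\quad(0\le j<n).$$
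Each $Q_j$ is $c$ times a convex combination of $Q$ and $Q'$. Hence
$$0\le Q_j\le cI,\qquad 0\le R_j\le c(1+1/n)I\le I .$$
In the group case, all these operators are equivariant, by functional calculus. Moreover, $R_j-Q_{j+1}=(c/n)D_+$. We thus have a chain of positive contractions
$$Q\ \ge\ Q_0\ \le\ R_0\ \ge\ Q_1\ \le\ R_1\ \ge\ \cdots\ \ge\ Q_n\ \le\ Q' .$$

Glue monotone couplings along this chain, choosing them invariant in the group case. A point of $Y\setminus Y'$ must be deleted at some downward step. The first downward step costs $\tau(Q)/n$, and each of the other $n$ costs $(c/n)\tau(D_+)$. Treating the upward steps in the same way, we obtain
$$\mathbb E\,\#(Y\setminus Y')\le\frac{\tau(Q)}n+\tau(D_+),\qquad \mathbb E\,\#(Y'\setminus Y)\le\frac{\tau(Q')}n+\tau(D_-).$$

The set of couplings is weakly compact, invariance is preserved under weak limits, and both left sides are weakly continuous. A limit point as $n\to\infty$ proves Proposition 3.1. In the group case, adding the two bounds gives $\bar d\le\tau(D_+)+\tau(D_-)=\|D\|_1$. ∎

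**Proposition 3.3.** *There is a coupling with $\mathbb E|X\setminus Y|\le\sqrt{N\delta}+\delta/2$, and the leading term is optimal.*

*Proof.* Assume $N\ge1$, and put $\epsilon=\delta/N$. Let $P_j$ denote $P$ acting on the $j$th variable. Then $\|(I-P_j)\Phi\|^2=\epsilon$ for every $j$.

*Step 1: deleting particles outside $H$.* Adjoin to $\mathcal X$ an atom $\dagger$ of mass one. On the enlarged one-particle space, define the completely positive, trace-preserving map
$$\mathcal M(\sigma)=P\sigma P+\operatorname{tr}[(I-P)\sigma]\,|\dagger\rangle\langle\dagger| .$$
Let $\mathcal M_j$ act on the $j$th variable. These maps commute. Set $\rho_0=|\Phi\rangle\langle\Phi|$ and $\rho_j=\mathcal M_j\rho_{j-1}$. Define probability measures on $(\mathcal X\cup\{\dagger\})^N$ by $\nu_j(B)=\operatorname{tr}(1_B\rho_j)$.

Since $\mathcal M_j$ preserves the trace, $\nu_{j-1}$ and $\nu_j$ have the same marginal on the coordinates other than $j$. For a Borel set $B$, put $g=\mathcal M_1^*\cdots\mathcal M_{j-1}^*(1_B)$, so that $0\le g\le I$. Since $\mathcal M_j\rho_0\ge|P_j\Phi\rangle\langle P_j\Phi|$,
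$$\nu_{j-1}(B)-\nu_j(B)=\operatorname{tr}\bigl[g(\rho_0-\mathcal M_j\rho_0)\bigr]\le\operatorname{tr}\bigl(|\Phi\rangle\langle\Phi|-|P_j\Phi\rangle\langle P_j\Phi|\bigr)_+ .$$
The last operator is supported on the span of the orthogonal vectors $P_j\Phi$ and $(I-P_j)\Phi$. For $0<\epsilon<1$, its matrix in the corresponding orthonormal basis is
$$\begin{pmatrix}0&\sqrt{\epsilon(1-\epsilon)}\\ \sqrt{\epsilon(1-\epsilon)}&\epsilon\end{pmatrix}.$$
Its positive eigenvalue is $\tfrac12\bigl(\epsilon+\sqrt{4\epsilon-3\epsilon^2}\bigr)$, and this formula also covers $\epsilon\in\{0,1\}$. The total variation distance between $\nu_{j-1}$ and $\nu_j$ is therefore at most $\sqrt\epsilon+\epsilon/2$.

*Step 2: coupling the steps.* Disintegrate $\nu_{j-1}$ and $\nu_j$ over their common marginal, and couple the conditional laws of coordinate $j$ maximally. The two vectors then agree off coordinate $j$. They differ at $j$ with probability equal to the total variation distance.

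Glue these $N$ couplings. Let $X$ be the set of coordinates of the initial vector, and let $X'$ be the set of coordinates of the final vector other than $\dagger$. Then $X\sim\mu_\Phi$, and
$$\mathbb E|X\setminus X'|\le N(\sqrt\epsilon+\epsilon/2)=\sqrt{N\delta}+\delta/2 .$$

*Step 3: the survivors are dominated.* For $J\subseteq\{1,\dots,N\}$, put
$$\Phi_J=\prod_{j\in J}P_j\prod_{j\notin J}(I-P_j)\,\Phi,\qquad \sigma_J=\operatorname{tr}_{J^c}|\Phi_J\rangle\langle\Phi_J| .$$
Then $\rho_N=\sum_J\sigma_J\otimes|\dagger\rangle\langle\dagger|^{\otimes J^c}$. In the variables indexed by $J$, the vector $\Phi_J$ is antisymmetric and lies in $H^{\otimes J}$. So the range of $\sigma_J$ is contained in $\Lambda^{|J|}H$.

Diagonalizing each $\sigma_J$ expresses the law of $X'$ as a finite mixture of laws $\mu_\Psi$, with $\Psi\in\Lambda^kH$ and $0\le k\le N$. Proposition 2.1 gives a coupling with $X'\subseteq Y$. Gluing it to the coupling of Step 2 proves (2).

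*Step 4: optimality.* Choose $\theta\in[0,\pi/2]$ with $N\sin^2\theta=\delta$, and put $t=\pi/4-\theta/2$. Let $E$ consist of $N$ pairs of sites. Let $H$ be spanned by one copy of $(\cos t,\sin t)$ on each pair, and let $\Phi$ be the wedge product of one copy of $(\sin t,\cos t)$ on each pair.

The two vectors on a pair have inner product $\sin2t=\cos\theta$, so $\operatorname{tr}[(I-P)\gamma]=\delta$. At the second site of each pair, the occupation probability of $X$ exceeds that of $Y$ by $\cos2t=\sin\theta$. Every coupling therefore has $\mathbb E|X\setminus Y|\ge N\sin\theta=\sqrt{N\delta}$. ∎

**Corollary 3.1.** *If $\dim H=N$, there is a coupling with $\mathbb E|X\triangle Y|\le\sqrt{2N\eta}+\eta/2$, and the lower bound $\eta$ holds in an eigenbasis of $\gamma-P$.*

*Proof.* Since $\operatorname{tr}(\gamma-P)=0$,
$$\delta=\operatorname{tr}[(I-P)(\gamma-P)]\le\operatorname{tr}(\gamma-P)_+=\eta/2 .$$
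Since $|X|=|Y|$, we have $|X\triangle Y|=2|X\setminus Y|$, and (2) gives the upper bound.

In any orthonormal basis, $\Pr(x\in X)=\gamma_{xx}$ and $\Pr(x\in Y)=P_{xx}$. Hence $\mathbb E|X\triangle Y|\ge\sum_x|\gamma_{xx}-P_{xx}|$. This sum equals $\eta$ in an eigenbasis of $\gamma-P$. ∎

**Proposition 4.1.** *The process of $\Delta^mF$ is a subset of the $\beta=2$ ensemble with $M=m(N-1)+r+1$ points.*

*Proof.* Let $H\subset L^2(w)$ be the space of polynomials of degree less than $M$. It has dimension $M$, and $\omega_H$ is proportional to the Vandermonde determinant in $M$ variables. Thus $\mathbf P^H$ is the $M$-point ensemble with $\beta=2$.

Since $m$ is odd, $\Delta^mF$ is antisymmetric. It has degree less than $M$ in each variable, so it belongs to $\Lambda^NH$. It is nonzero there because $w$ has infinite support. Proposition 2.1 now applies.

Suppose next that $F=1$ and that $w$ has unbounded support. With respect to $w$, the intensity of the $\beta=2m$ ensemble is asymptotic to a positive constant times $|z|^{2m(N-1)}$ as $|z|\to\infty$. The intensity of the $M'$-point ensemble with $\beta=2$ is asymptotic to a positive constant times $|z|^{2(M'-1)}$. An inclusion orders the intensities $w$-almost everywhere, so it forces $M'-1\ge m(N-1)$. ∎

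**Corollary 4.1.** *$\mathrm{Sine}_{2m}$ at intensity $1/m$ is a subset of the sine process, under a translation-invariant coupling.*

*Proof.* We use the following published result. For each $\beta>0$, the angles of the $N$-point circular $\beta$-ensemble, multiplied by $N/2\pi$, converge in law in the vague topology (Killip and Stoiciu, 2009). The limit is the $\mathrm{Sine}_\beta$ process of Valkó and Virág (2009), scaled to unit intensity (Nakano, 2014).

Apply Proposition 4.1 with $w$ uniform on the circle and $F=1$. Rotate the coupled pair by an independent uniform angle, which preserves both marginals. Multiply all angles by $M/2\pi$, and extend both configurations periodically to $\mathbb R$. The resulting pair is nested and jointly translation invariant.

Since $M/N\to m$, its marginals converge to the two stated processes. The pairs are therefore tight. Any limit point is translation invariant, and it is nested because the relation $\xi\le\xi'$ between locally finite measures is vaguely closed. ∎
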